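\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{Linear crossing families and long noncrossing paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a set of $n\ge 2$ points in the plane, no three on a line. We prove that $X$ spans at least $\lfloor n/180\rfloor$ pairwise crossing segments. This settles a problem of Aronov, Erd\H{o}s, Goddard, Kleitman, Klugerman, Pach and Schulman, and improves the bound $n^{1-o(1)}$ of Pach, Rubin and Tardos.

We also prove that if the segments spanned by $X$ are colored red and blue, then some monochromatic noncrossing path has at least $n/192$ edges. Hence the geometric Ramsey number of paths is linear. This improves the bound $\Omega(n^{2/3})$ of K\'arolyi, Pach, T\'oth and Valtr on the length of the path.

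Up to the constants, both results extend to all dense geometric graphs.
\end{abstract}

\section{Introduction}

This note gives linear lower bounds for two problems on segments spanned by a planar point set. In both cases we use an equipartition to select two subsets of the points, and then sweep these subsets by a moving line. We begin with the terminology.

\paragraph{Definitions.}
All point sets are finite, lie in the plane and are in \emph{general position}, that is, no three points are collinear. A \emph{geometric graph} is a graph whose vertices form such a set and whose edges are straight segments. Two segments \emph{cross} if they have a common interior point. A \emph{crossing family} is a set of pairwise crossing segments. A path is \emph{noncrossing} if no two of its edges cross, and its \emph{length} is the number of its edges.

Two nonempty sets $A$ and $B$ are \emph{separated} if they lie in opposite open halfplanes of some line. A segment, or a pair of points, is \emph{mixed} if it has one point in $A$ and one in $B$. A line \emph{splits} a set if both of its open sides contain points of the set. A \emph{splitting pair} is a pair of points of $A$ whose line splits $B$, or a pair of points of $B$ whose line splits $A$. We write $\iota(A,B)$ for the number of splitting pairs.

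\paragraph{The results.}
Aronov et al.~\cite{aronov} asked whether every point set spans a crossing family of linear size. Our first theorem shows that it does.

\begin{theorem}\label{thm_crossing}
Every set of $n$ points in general position in the plane spans a crossing family of size at least $\lfloor n/180\rfloor$.
\end{theorem}

K\'arolyi, Pach, T\'oth and Valtr~\cite{kptv} left open whether every $2$-colored complete geometric graph has a monochromatic noncrossing path of linear length. Our second theorem settles this question.

\begin{theorem}\label{thm_ramsey}
If the edges of a complete geometric graph with $n\ge 2$ vertices are colored with two colors, then there is a monochromatic noncrossing path of length at least $n/192$.
\end{theorem}

Apart from the values of the constants, the two theorems are contained in the following density statement.

\begin{theorem}\label{thm_dense}
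There is an absolute constant $c>0$ with the following property. For every $\delta>0$, every geometric graph with $n$ vertices and at least $\delta n^2$ edges contains a crossing family of size at least $c\delta^3n$ and a noncrossing path of length at least $c\delta^3n$.
\end{theorem}

In particular, such a graph has at least $c\delta^3n/2$ pairwise disjoint edges. It also follows that $n$ red and $n$ blue points span $\Omega(n)$ pairwise crossing red--blue segments, and that Theorem~\ref{thm_ramsey} holds for $q$ colors with a path of length $\Omega(n/q^3)$.

The core of the paper consists of two lemmas about separated sets. They show that each splitting pair is responsible for the loss of only a bounded number of mixed segments.

\begin{lemma}\label{lemma_levels}
Let $A$ and $B$ be separated sets with $A\cup B$ in general position.
\begin{enumerate}
\item[\rm(i)] The mixed segments, with at most $2\iota(A,B)$ exceptions, can be partitioned into at most $|A|+|B|-1$ crossing families.
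\item[\rm(ii)] If $|A|=|B|=m$, then there is a crossing family of at least $m-\sqrt{2\iota(A,B)}$ mixed segments.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemma_tokens}
Let $A$ and $B$ be separated sets with $A\cup B$ in general position. Every set $E$ of mixed segments contains a noncrossing path of length at least
\[
\frac{2\bigl(|E|-\iota(A,B)\bigr)}{|A|+|B|}.
\]
\end{lemma}

In Section~\ref{section_aux} we find separated sets of linear size with few splitting pairs. Section~\ref{section_crossing} contains the proofs of Lemma~\ref{lemma_levels} and Theorem~\ref{thm_crossing}, and Section~\ref{section_paths} those of Lemma~\ref{lemma_tokens} and Theorem~\ref{thm_ramsey}. Theorem~\ref{thm_dense} is deduced in Section~\ref{section_dense}.

\paragraph{Relation to previous results.}
Aronov et al.~\cite{aronov} found crossing families of size $\sqrt{n/12}$. They used \emph{mutually avoiding} sets, which are separated sets with $\iota(A,B)=0$. Valtr~\cite{valtr} showed that in some $n$-point sets, mutually avoiding subsets of equal size have only $O(\sqrt n)$ points. To our knowledge, the best lower bound so far was the following.

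\begin{theorem}[Pach--Rubin--Tardos~\cite{prt}]\label{thm_prt}
Every set of $n$ points in general position in the plane spans a crossing family of size $n/2^{O(\sqrt{\log n})}$.
\end{theorem}

The same authors found $n^{1-o(1)}$ pairwise crossing edges, and as many pairwise disjoint edges, in dense geometric graphs. The parameter $\iota$, and the step of passing to two subsets for which it is small, come from their work. They subdivide the two subsets recursively and lose a constant factor in each round. Lemma~\ref{lemma_levels} replaces the whole recursion by one averaging argument. In the other direction, Aichholzer et al.~\cite{aichholzer} constructed $n$-point sets whose crossing families have at most $8\lceil n/41\rceil$ segments.

For paths, the best general bound known to us was the following.

\begin{theorem}[K\'arolyi--Pach--T\'oth--Valtr~\cite{kptv}]\label{thm_kptv}
Every complete geometric graph with $n$ vertices and $2$-colored edges has a monochromatic noncrossing path of length $\Omega(n^{2/3})$.
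\end{theorem}

For points in convex position a linear bound was known; it comes from Perles' zigzag argument, see~\cite{kptv}. Lemma~\ref{lemma_tokens} can be read as a version of that argument which tolerates splitting pairs.

Our method has parallels in the work of Holmsen, Kyn\v{c}l and Valculescu~\cite{hkv} on near equipartitions of colored point sets into disjoint islands. We share two devices with it, both of which have a longer history. The first is to thicken the points to small balls, apply a continuous equipartition theorem, return to the points, and cut the resulting parts again. The second is to move a halfplane containing a prescribed number of points, while the count of one color changes in unit steps (see also~\cite{besp,lovasz}). In~\cite{hkv} this motion is used to find one good position of the halfplane. Here every unit step supplies a segment, and we count the points that the halfplane passes more than once.

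Lemma~\ref{lemma_levels} is also related to a theorem of Pach and Solymosi~\cite{ps}: a set of $2m$ points spans $m$ pairwise crossing segments if and only if it has exactly $m$ halving lines. The tokens in the proof of Lemma~\ref{lemma_tokens} are modeled on the well-known ``pedestrian'' argument for monotone trails in edge-ordered graphs~\cite{winkler}.

Finally, Bose, Hurtado, Rivera-Campo and Wood~\cite{bose} asked whether, for some constant $\gamma<1$, the edges of every complete geometric graph with $n$ vertices can be partitioned into at most $\gamma n$ plane subgraphs. Dumitrescu and Pach~\cite{dp} proved this for dense point sets. It was observed in~\cite{bose} that crossing families give such partitions, so Theorem~\ref{thm_crossing} answers the question in general.

\begin{corollary}\label{cor_trees}
The edges of every complete geometric graph with $n$ vertices can be partitioned into at most $n-\lfloor n/180\rfloor$ plane trees.
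\end{corollary}

\section{Auxiliary results}
\label{section_aux}

The explicit constants come from a partition into twelve equal parts. We use two known equipartition theorems.

\begin{theorem}[Ceder~\cite{ceder}; see also~\cite{bukh}]\label{thm_ceder}
For every finite absolutely continuous measure in the plane, there are three concurrent lines that divide the plane into six sectors of equal measure.
\end{theorem}

\begin{theorem}[The discrete ham sandwich theorem~{\cite[Section 3.1]{matousek_book}}]\label{thm_ham}
Let $Y$ and $Z$ be disjoint planar sets of even sizes with $Y\cup Z$ in general position. Then some line avoids $Y\cup Z$ and has exactly half of $Y$ and half of $Z$ on each side.
\end{theorem}

\begin{lemma}\label{lemma_twelve}
Let $X$ be a set of $n\ge 48$ points in general position, and let $m=\lfloor n/24\rfloor-1$. Then there are separated sets $A,B\subset X$ with
\[
|A|=|B|=m \qquad\text{and}\qquad \iota(A,B)\le \tfrac38\, m(m-1).
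\]
\end{lemma}

\begin{proof}
Around the points of $X$ draw disjoint closed discs, so small that no line meets three of them, and spread a unit mass uniformly over each disc. Theorem~\ref{thm_ceder} gives open sectors $W_1,\dots,W_6$, in cyclic order, each of measure $n/6$. The two lines bounding a sector meet at most four discs. Hence each sector contains at least $n/6-4\ge 4m$ points of $X$.

We keep only $W_1$, $W_3$ and $W_5$. Each of them is separated from the union of the other two by one of the three lines. So a point of one of these sectors never lies between points of the other two. Therefore no line meets all three of them.

In each of the three sectors choose $4m$ points of $X$. Halve them by a line that avoids them, and bisect both halves by a second line using Theorem~\ref{thm_ham}. The two lines define four open quadrants with $m$ chosen points each. We call these sets of $m$ points \emph{cells}. A line meets at most three of the four quadrants, so it splits at most three cells of one sector.

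Now take two points of one cell. Their line meets at most one of the other two sectors, and so it splits at most three cells outside their own sector. There are $12$ cells and $48$ unordered pairs $\{A,B\}$ of cells from different sectors. All these pairs are separated, and summing over them gives
\[
\sum_{\{A,B\}}\iota(A,B)\le 12\cdot\binom m2\cdot 3=18\,m(m-1).
\]
One of the $48$ terms is at most $\frac38m(m-1)$.
\end{proof}

\subsubsection*{Finer partitions}

For Theorem~\ref{thm_dense} we need parts with an arbitrarily small proportion of splitting pairs. We use the planar case of Matou\v{s}ek's simplicial partition theorem, stated here for points in general position.

\begin{theorem}[Matou\v{s}ek~\cite{matousek_partition}]\label{thm_partition}
There is an absolute constant $C$ with the following property. Let $X$ be a set of $n$ points in general position in the plane, let $s$ be an integer with $3\le s<n$, and let $r=n/s$. Then $X$ can be partitioned into classes of sizes at least $s$ and less than $2s$ so that every line meets the convex hulls of at most $C\sqrt r$ classes.
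\end{theorem}

Put $K=8C+2$ and $c=1/(16K^2)$. For disjoint sets $A,B$ of vertices of a graph, let $e(A,B)$ denote the number of edges between them.

\begin{lemma}\label{lemma_pair}
Let $G$ be a geometric graph with $n$ vertices and at least $\delta n^2$ edges, and suppose that $c\delta^3n>1$. Then there are separated sets $A,B$ of vertices such that
\[
e(A,B)-2\iota(A,B)\ge c\delta^3n\,\bigl(|A|+|B|\bigr).
\]
\end{lemma}

\begin{proof}
Let $r_0=4K^2/\delta^2$ and $s=\lfloor n/r_0\rfloor$. Since $\delta\le 1/2$, the assumption gives $n>8r_0$. Thus $8\le s<n$, and $r=n/s$ satisfies $r_0\le r\le 2r_0$. Apply Theorem~\ref{thm_partition} to the vertex set. There are at most $r$ classes. Call a pair of classes \emph{good} if a vertical line separates them. We make three estimates.

First, at most $r\cdot 2s^2\le 2n^2/\sqrt r$ edges have both endpoints in one class.

Second, if a pair of classes is not good, then the vertical line through a leftmost point of one of them meets the convex hull of the other. So at most $r\cdot C\sqrt r$ pairs are not good, and they carry at most $Cr^{3/2}\cdot 4s^2=4Cn^2/\sqrt r$ edges.

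Third, the line through two points of one class splits at most $C\sqrt r$ classes. So the sum of $\iota(A,B)$ over the good pairs is at most $r\cdot 2s^2\cdot C\sqrt r=2Cn^2/\sqrt r$.

Together, these estimates give
\[
\sum_{\{A,B\}\text{ good}}\bigl(e(A,B)-2\iota(A,B)\bigr)\ge \delta n^2-\frac{Kn^2}{\sqrt r}\ge\frac{\delta n^2}{2}.
\]
The sum of $|A|+|B|$ over the same pairs is at most $rn\le 2r_0n$. Hence for some good pair the ratio of the two summands is at least $\delta n/(4r_0)=c\delta^3n$.
\end{proof}

\section{Proof of Theorem~\ref{thm_crossing}}
\label{section_crossing}

In this section and the next, we choose a separating line of $A$ and $B$ as the $x$-axis, with $A$ above it and $B$ below it. After a small perturbation of the axis, we may assume that no line through two points of $A\cup B$ is horizontal, and that no two such lines meet on the axis. Every non-horizontal line is directed upwards, which determines its left and right side.

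\begin{proof}[Proof of Lemma~\ref{lemma_levels}]
We say that a pair of points of $A\cup B$ has \emph{level} $s$ if exactly $s-1$ points of $A\cup B$ lie strictly to the left of its line. The possible levels are $1,\dots,|A|+|B|-1$. We fix $s$ and construct a crossing family from the mixed pairs of level $s$.

For $\theta\in[0,\pi]$, order the points by decreasing value of the function
\[
f_\theta(x,y)=y\cos\theta-x\sin\theta.
\]
We think of $\theta$ as time. Two points are tied at exactly one time, namely the direction $\theta\in(0,\pi)$ of their line, and at that time they change their order. The points with a larger value of $f_\theta$ are then exactly those strictly to the left of this line.

Let $S$ be the set of the first $s$ points in the order. It changes precisely when the points in positions $s$ and $s+1$ are tied, that is, at the directions of the pairs of level $s$. At such a time one point of the pair leaves $S$ and the other one enters. We call this an \emph{exchange}. The remaining points of $S$ lie strictly to the left of the line of the pair, and the remaining points outside $S$ lie strictly to its right.

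At time $0$ all points of $A$ precede all points of $B$. So in a mixed exchange it is always the point of $A$ that leaves and the point of $B$ that enters. The other exchanges do not affect $|S\cap A|$ or $|S\cap B|$. At time $\pi$ the order is reversed, so the number of mixed exchanges is
\begin{equation}\label{eq_mixed}
M_s=\min(s,|B|)-\max(0,s-|A|)\ge 1.
\end{equation}

Let $J$ be the closed time interval from the first to the last mixed exchange, and let $\iota_s$ be the number of non-mixed exchanges during $J$.

\begin{observation}\label{obs_split}
Every non-mixed exchange during $J$ is an exchange of a splitting pair.
\end{observation}

Indeed, at least one mixed exchange precedes it and at least one follows it. Hence at that time $S$ contains some but not all points of $A$, and some but not all points of $B$. If the exchanged points belong to $A$, then their line has $S\cap B$ on its left and $B\setminus S$ on its right, so it splits $B$. The case of two points of $B$ is symmetric.

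Each pair has only one level, so Observation~\ref{obs_split} gives
\begin{equation}\label{eq_sum}
\sum_s\iota_s\le\iota(A,B).
\end{equation}

We say that a point of $A$ makes a \emph{forward step} when it leaves $S$ and a \emph{backward step} when it enters $S$. For points of $B$ the two terms are interchanged. A mixed exchange consists of two forward steps, and any other exchange consists of one forward and one backward step. Thus exactly $\iota_s$ backward steps are made during $J$.

Call a point \emph{unstable} if it makes a backward step during $J$. The forward and backward steps of a point alternate. So a point with $j\ge1$ backward steps during $J$ makes at most $j+1\le 2j$ forward steps during $J$. It follows that at most $2\iota_s$ mixed exchanges involve an unstable point. Let $F_s$ be the set of segments given by the other mixed exchanges. Then
\begin{equation}\label{eq_Fs}
|F_s|\ge M_s-2\iota_s.
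\end{equation}

We claim that $F_s$ is a crossing family. Let $ab$ and $a'b'$ be segments of $F_s$, with $a,a'\in A$ and $b,b'\in B$, exchanged at times $\theta<\theta'$, respectively. None of these points is unstable, so each of them makes exactly one step during $J$. In particular, the four points are distinct. At time $\theta$, the point $a'$ is still in $S$ and $b'$ is still outside $S$. Hence the line $ab$ strictly separates $a'$ from $b'$. At time $\theta'$, the point $a$ is outside $S$ and $b$ is in $S$. Hence the line $a'b'$ strictly separates $a$ from $b$. So the two segments cross.

Part (i) now follows from~\eqref{eq_sum} and~\eqref{eq_Fs}, since every mixed segment is exchanged at exactly one level.

For part (ii), let $y=\sqrt{2\iota(A,B)}$. We may assume that $y<m$. Let $w=\lfloor y\rfloor+1\le m$. By~\eqref{eq_mixed} we have $M_s=m-|m-s|$. Summing~\eqref{eq_Fs} over the $2w-1$ levels with $|m-s|<w$, we get
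\[
\sum_{|m-s|<w}|F_s|\ge(2w-1)m-w(w-1)-y^2\ge(2w-1)(m-y).
\]
The last inequality is equivalent to $(y-w)(y-w+1)\le0$. So one of these families has at least $m-y$ segments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_crossing}]
We may assume that $n\ge180$. Take $A$, $B$ and $m>n/24-2$ from Lemma~\ref{lemma_twelve}. By Lemma~\ref{lemma_levels}(ii), there is a crossing family of size at least
\[
\Bigl(1-\frac{\sqrt3}{2}\Bigr)m>\frac{2}{15}\Bigl(\frac n{24}-2\Bigr)>\frac{n}{180}-1.
\]
The size is an integer, so it is at least $\lfloor n/180\rfloor$.
\end{proof}

For completeness, we recall the argument from~\cite{bose} that gives the corollary.

\begin{proof}[Proof of Corollary~\ref{cor_trees}]
Take a crossing family of size $k=\lfloor n/180\rfloor$, and let $U$ be the set of its $2k$ endpoints. For each segment $pq$ of the family, form a plane tree as follows: take $pq$, join $p$ to the points of $U$ on the right of the ray from $p$ through $q$, and join $q$ to the points of $U$ on the right of the ray from $q$ through $p$. Two segments of the family are the diagonals of a convex quadrilateral, and each side of this quadrilateral belongs to exactly one of their two trees. So the $k$ trees partition the edges within $U$. The remaining edges can be partitioned into at most $n-2k$ stars centered outside $U$.
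\end{proof}

\section{Proof of Theorem~\ref{thm_ramsey}}
\label{section_paths}

In a path we cannot discard the unstable points afterwards. Instead, we let many paths grow at the same time, and skip an edge whenever it could cause a crossing.

We keep the coordinates from Section~\ref{section_crossing}. For $p\in A\cup B$ and $t\in\mathbb R$, let $\ell(p,t)$ be the line through $p$ and $(t,0)$. For distinct points $p,q\in A\cup B$, let $(t(p,q),0)$ be the point where the line $pq$ meets the axis. Different pairs have different values of $t(p,q)$.

\begin{observation}\label{obs_sides}
Let $p,q\in A\cup B$ be distinct. As $t$ increases, $q$ changes its side of $\ell(p,t)$ exactly once, at $t=t(p,q)$. It passes from the left side to the right side if $p$ and $q$ belong to the same one of the sets $A,B$ and $q$ is farther from the axis than $p$. In all other cases it passes from the right side to the left side.
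\end{observation}

\begin{proof}
Write $p=(x_p,y_p)$ and $q=(x_q,y_q)$. The line $\ell(p,t)$ reaches the height $y_q$ at the abscissa $t(1-y_q/y_p)+x_py_q/y_p$. This is a decreasing function of $t$ if $y_q/y_p>1$, and an increasing one if $y_q/y_p<1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma_tokens}]
Place one token on each point of $A\cup B$, and let the time $t$ run from $-\infty$ to $+\infty$. The \emph{line of a token} that sits on $p$ at time $t$ is $\ell(p,t)$. We say that a point is \emph{spent} for a token if it lies on or to the left of the line spanned by some edge that this token has already traversed.

The tokens move by the following rule. Let $ab\in E$, with $a\in A$ and $b\in B$, and consider the time $t(a,b)$. If $b$ is spent for the token on $a$, or $a$ is spent for the token on $b$, then the edge $ab$ is \emph{blocked} and nothing happens. Otherwise the two tokens trade places, each of them traversing $ab$.

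Thus every point always carries exactly one token. At the time of a trade both tokens have the line $ab$, so the line of each token depends continuously on time.

Each token walks along a noncrossing path. Indeed, let $v_0v_1\dots v_L$ be its walk. By the rule, whenever $j\ge i+2$, the point $v_j$ lies strictly to the right of the line $v_iv_{i+1}$. Hence the vertices are distinct and no later edge crosses $v_iv_{i+1}$.

Every edge of $E$ that is not blocked is traversed by two tokens, and there are $|A|+|B|$ tokens. It therefore suffices to show that at most $\iota(A,B)$ edges are blocked. We assign a splitting pair to each blocked edge, in an injective way.

Suppose that $ab$ is blocked at time $t_0=t(a,b)$ because $b$ is spent for the token $\tau$ on $a$. (If only the other reason applies, interchange the roles of $A$ and $B$ in what follows.) Let $t_1<t_0$ be the last time at which $\tau$ traversed an edge having $b$ on its line or to the left of it. The token $\tau$ does not sit on $b$ at any time in $(t_1,t_0)$. Otherwise it would have to leave $b$ in this interval, along an edge containing $b$, contrary to the choice of $t_1$.

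Just after time $t_1$, the point $b$ is strictly to the left of the line of $\tau$. If $b$ is strictly to the left at time $t_1$, this holds by continuity. If $b$ is on the line at time $t_1$, then $\tau$ has just moved from $b$ to a point of $A$, and the claim follows from Observation~\ref{obs_sides}. By the same observation, just before time $t_0$ the point $b$ is strictly to the right of the line of $\tau$.

Hence $b$ lies on the line of $\tau$ at some time in $(t_1,t_0)$, and there are finitely many such times. Let $t_2$ be the last of them. Then $t_2=t(p,b)$, where $p\ne b$ is the position of $\tau$. The token does not move at time $t_2$, since it could only move to $b$. During $(t_2,t_0)$ the point $b$ is on the right of the line of $\tau$. By Observation~\ref{obs_sides}, this means that $p\in B$ and that $b$ is farther from the axis than $p$.

We check that $\{p,b\}$ is a splitting pair. The token $\tau$ has moved before time $t_2$, so it came to $p$ from some $a'\in A$, at time $t(p,a')<t_2$. It sits on $a\in A$ at time $t_0$, so it goes on from $p$ to some $a''\in A$, at time $t(p,a'')>t_2$. By Observation~\ref{obs_sides}, the line $\ell(p,t_2)$, which is the line $pb$, has $a'$ strictly on its left and $a''$ strictly on its right. So it splits $A$.

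We assign the pair $\{p,b\}$ to the edge $ab$. The edge can be recovered from the pair. The pair determines the time $t_2$, and $b$ is its point farther from the axis. The token $\tau$ is the one sitting on the other point at time $t_2$. Finally, $t_0$ is the first time after $t_2$ at which $b$ lies on the line of $\tau$, and $t_0$ determines the edge. So the assignment is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ramsey}]
For $n<48$ a single edge suffices. Otherwise take $A$, $B$ and $m>n/24-2$ from Lemma~\ref{lemma_twelve}. One of the two colors appears on at least $m^2/2$ mixed edges. By Lemma~\ref{lemma_tokens}, these edges contain a noncrossing path of length at least
\[
\frac1m\Bigl(\frac{m^2}{2}-\frac{3m(m-1)}{8}\Bigr)=\frac{m+3}{8}>\frac{n}{192}. \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm_dense}}
\label{section_dense}

Let $c$ be the constant from Section~\ref{section_aux}. If $c\delta^3n\le1$, then a single edge suffices for both statements. Otherwise take $A$ and $B$ from Lemma~\ref{lemma_pair}, and let $E$ be the set of edges of the graph between them.

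By Lemma~\ref{lemma_levels}(i), at least $|E|-2\iota(A,B)$ edges of $E$ are covered by fewer than $|A|+|B|$ crossing families. One of these families contains at least
\[
\frac{|E|-2\iota(A,B)}{|A|+|B|}\ge c\delta^3n
\]
edges of $E$. The lower bound in Lemma~\ref{lemma_tokens} is at least twice the left-hand side, so $E$ also contains a noncrossing path of the required length. \qed

\section{Final remarks}

The largest crossing family guaranteed in an $n$-point set is now known to have between $\lfloor n/180\rfloor$ and $8\lceil n/41\rceil$ segments. We do not expect the constants in Theorems~\ref{thm_crossing} and~\ref{thm_ramsey} to be optimal. Most of the loss occurs in Lemma~\ref{lemma_twelve}. Indeed, for sets of size $m$ with $o(m^2)$ splitting pairs, Lemma~\ref{lemma_levels}(ii) gives $(1-o(1))m$ pairwise crossing segments, which is asymptotically best possible.

We do not know the right dependence on $\delta$ in Theorem~\ref{thm_dense}. Unbalanced complete bipartite graphs show that $\delta^3$ cannot be replaced by anything of larger order than $\delta$. The theorem implies that a geometric graph with no $k$ pairwise disjoint edges has $O(k^{1/3}n^{5/3})$ edges. This improves T\'oth's bound $O(k^2n)$~\cite{toth} when $k$ is much larger than $n^{2/5}$. Our argument does not give the conjectured bound $O(kn)$, because in a sparse graph the splitting pairs may outnumber the edges.

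\begin{thebibliography}{99}

\bibitem{aichholzer}
O. Aichholzer, J. Kyn\v{c}l, M. Scheucher, B. Vogtenhuber and P. Valtr, On crossing-families in planar point sets, \emph{Comput. Geom.} 107 (2022), 101899.

\bibitem{aronov}
B. Aronov, P. Erd\H{o}s, W. Goddard, D. J. Kleitman, M. Klugerman, J. Pach and L. J. Schulman, Crossing families, \emph{Combinatorica} 14 (1994), 127--134.

\bibitem{besp}
S. Bespamyatnikh, D. Kirkpatrick and J. Snoeyink, Generalizing ham sandwich cuts to equitable subdivisions, \emph{Discrete Comput. Geom.} 24 (2000), 605--622.

\bibitem{bose}
P. Bose, F. Hurtado, E. Rivera-Campo and D. R. Wood, Partitions of complete geometric graphs into plane trees, \emph{Comput. Geom.} 34 (2006), 116--125.

\bibitem{bukh}
B. Bukh, A point in many triangles, \emph{Electron. J. Combin.} 13 (2006), Note 10.

\bibitem{ceder}
J. G. Ceder, Generalized sixpartite problems, \emph{Bol. Soc. Mat. Mexicana (2)} 9 (1964), 28--32.

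\bibitem{dp}
A. Dumitrescu and J. Pach, Partitioning complete geometric graphs on dense point sets into plane subgraphs, in: \emph{Graph Drawing and Network Visualization (GD 2024)}, LIPIcs, 2024.

\bibitem{hkv}
A. F. Holmsen, J. Kyn\v{c}l and C. Valculescu, Near equipartitions of colored point sets, \emph{Comput. Geom.} 65 (2017), 35--42.

\bibitem{kptv}
G. K\'arolyi, J. Pach, G. T\'oth and P. Valtr, Ramsey-type results for geometric graphs, II, \emph{Discrete Comput. Geom.} 20 (1998), 375--388.

\bibitem{lovasz}
L. Lov\'asz, On the number of halving lines, \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 14 (1971), 107--108.

\bibitem{matousek_partition}
J. Matou\v{s}ek, Efficient partition trees, \emph{Discrete Comput. Geom.} 8 (1992), 315--334.

\bibitem{matousek_book}
J. Matou\v{s}ek, \emph{Using the Borsuk--Ulam Theorem}, Springer, Berlin, 2003.

\bibitem{prt}
J. Pach, N. Rubin and G. Tardos, Planar point sets determine many pairwise crossing segments, \emph{Adv. Math.} 386 (2021), 107779.

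\bibitem{ps}
J. Pach and J. Solymosi, Halving lines and perfect cross-matchings, in: \emph{Advances in Discrete and Computational Geometry}, Contemp. Math. 223, Amer. Math. Soc., 1999, 245--249.

\bibitem{toth}
G. T\'oth, Note on geometric graphs, \emph{J. Combin. Theory Ser. A} 89 (2000), 126--132.

\bibitem{valtr}
P. Valtr, On mutually avoiding sets, in: \emph{The Mathematics of Paul Erd\H{o}s II}, Springer, 1997, 324--328.

\bibitem{winkler}
P. Winkler, Puzzled: Solutions and sources, \emph{Comm. ACM} 51 (2008), no.~9.

\end{thebibliography}

\end{document}
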